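\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,stmaryrd}

\numberwithin{equation}{section}

\newtheorem{ThmS}{Theorem}[section]
\newtheorem{DefS}[ThmS]{Definition}
\newtheorem{LemS}[ThmS]{Lemma}
\newtheorem{PropS}[ThmS]{Proposition}
\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Def}[Thm]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\wh}{\widehat}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Mod}{\text{-}\mathrm{Mod}}
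\newcommand{\fg}{\text{-}\mathrm{mod}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\re}{Re}

\title[Stratification of Bernstein blocks]
{Stratification of Bernstein blocks by asymptotic Hecke algebras for general reductive $p$-adic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Bernstein block, asymptotic Hecke algebra, standard module, affine highest weight category}
\subjclass[2020]{22E50, 20C08, 16E35}

\begin{document}

\begin{abstract}
We prove that every Bernstein block of a reductive $p$-adic group is stratified, in the homological sense familiar from affine quasihereditary algebras, by the discrete series of Levi subgroups, and that the strata are the module categories of the components of the Braverman--Kazhdan asymptotic Hecke algebra.
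This gives a BGG reciprocity for Langlands standard modules, a semiorthogonal decomposition of the derived category, and an isomorphism between the algebraic $K$-groups of the Hecke algebra and of the asymptotic Hecke algebra.
Such stratifications were known for special blocks, through Kazhdan--Lusztig bases, types or perverse sheaves.
We use none of these, and impose no condition on the group or on the block.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected reductive group over a non-archimedean local field.
The category of smooth complex representations of $G$ is a product of \textit{Bernstein blocks} \cite{Ber}, and each block is the module category of an algebra $\cH$ which is finite over its center.
The tempered part of a block has a finer structure.
Harish-Chandra's Plancherel theorem \cite{Wa} splits its Schwartz algebra into a product indexed by finitely many classes $\fd_1,\ldots,\fd_l$ of discrete series of Levi subgroups, taken up to conjugation and unramified twist.
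The algebra $\cH$ does not split in this way, because the induced families meet at nonunitary parameters.
For instance, the Steinberg representation of $PGL_2$ is a constituent of an unramified principal series.

For the Iwahori block of a split group, there is a substitute for the splitting.
Lusztig's two-sided cells give a chain of ideals in the affine Hecke algebra, and a homomorphism to the \textit{asymptotic Hecke algebra}, which does split \cite{Lu}.
In type $A$, Koenig--Xi \cite{KX} showed that the layers of this chain are idempotent and projective, so that the derived category is glued from those of commutative rings; see \cite{GM} for affine cellularity in rank two.
The blocks of $GL_n$ had been stratified by their tempered components by Schneider--Zink \cite{SZ}, using types.
Geometry gives further examples.
Kato \cite{Ka} proved a reciprocity of BGG type for extension algebras of perverse sheaves, which include graded Hecke algebras with geometric parameters, and Kleshchev \cite{Kl} axiomatized this structure under the name of \textit{affine highest weight category}.

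These methods need an explicit model of the block.
To our knowledge, it has remained open whether an arbitrary block has a stratification of this kind, and what the strata should be.
The known general results concern irreducible representations, traces and Grothendieck groups.
Solleveld \cite{So} used a chain of ideals
\[ \cH=I_0\supseteq I_1\supseteq\cdots\supseteq I_l=\{0\},
\]
where $I_k$ is the annihilator of the families induced from $\fd_1,\ldots,\fd_k$ in a suitable numbering, to study periodic cyclic homology.
Dat \cite{Da} described $K_0(\cH)\otimes\mathbb{Q}$ in terms of the discrete series of Levi subgroups.
Braverman--Kazhdan \cite{BK} defined an asymptotic Hecke algebra $\cJ=\cJ_1\times\cdots\times\cJ_l$ for every block by a Paley--Wiener condition, and Suzuki \cite{Su} compared the Hochschild homologies of $\cH$ and $\cJ$, following a conjecture of Bezrukavnikov--Braverman--Kazhdan (see \cite{BDD}).
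At the level of categories, extensions between tempered representations are understood by the work of Meyer \cite{Me} and Opdam--Solleveld \cite{OS}.

In this paper we solve the problem for all groups and all blocks (Theorem \ref{Thm:main}).
We show that $I_{k-1}/I_k$ is an idempotent ideal of $\cH/I_k$ which is projective on both sides, and that
\[ \End_{\cH^{\op}}(I_{k-1}/I_k)\cong\cJ_k.
\]
Thus the analytically defined algebra $\cJ$ has a purely ring-theoretic description, and there is a semiorthogonal decomposition
\[ D^b(\cH\fg)=\big\langle D^b(\cJ_1\fg),\ldots,D^b(\cJ_l\fg)\big\rangle,
\]
which can be viewed as an algebraic form of the Plancherel theorem.
It follows that $\cH\to\cJ$ induces an isomorphism on every additive invariant, and in particular on all algebraic $K$-groups with integral coefficients (Corollary \ref{Cor:K}).
After completion at an infinitesimal character, projective modules are filtered by deformations of Langlands standard modules, with multiplicities given by a BGG reciprocity (Theorem \ref{Thm:BGG}).
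When the relevant $R$-groups are trivial, the completed block is an affine highest weight category (Corollary \ref{Cor:hw}).
Otherwise several simple modules share a stratum, and we do not claim that our chain can be refined to an affine heredity chain.

The argument runs as follows.
We first complete $\cH$ at a maximal ideal of its center.
A formal family induced from a discrete series, along a parabolic subgroup for which its exponent is dominant, has no higher extensions with any irreducible representation whose Langlands exponent is not longer.
This follows from second adjointness and Meyer's vanishing theorem, and it implies that these families filter the projective modules.
The resulting local filtrations depend on real exponents and on chambers, so it is not clear a priori that they come from ideals of $\cH$.
They do for two reasons.
At a fixed infinitesimal character, the length of the Langlands exponent is determined by the class $\fd_k$.
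Also, generic irreducibility of the families identifies the local ideals with annihilators.
Finally we compare $\cJ_k$ with the endomorphism algebra of the layer $I_{k-1}/I_k$, by the double centralizer theorem at the generic point and by the local structure at the closed points.
(For quantum affine algebras, a comparison with the endomorphism algebra of a bimodule along a heredity chain is carried out in \cite{Na}.)

Section \ref{Section:chains} contains the ring theory that we need.
In Section \ref{Section:groups} we recall facts on tempered representations and the Langlands classification, and we number the classes $\fd_k$.
Deformed standard modules are studied in Section \ref{Section:standard}.
After recalling the definition of $\cJ$ in Subsection \ref{Subsection:J}, we state a key proposition in Subsection \ref{Subsection:main} and deduce the main theorem and its corollaries from it.
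The proposition is proved in Subsection \ref{Subsection:proof}.\\

\noindent\textbf{Convention.}\ \
Modules are left modules unless stated otherwise.
For a ring $B$, we write $B\Mod$ (resp.\ $B\fg$) for the category of all (resp.\ finitely generated) modules, $D(B)$ for the derived category of $B\Mod$, and $\Perf(B)$ for its subcategory of perfect complexes.
By $\add M$ we mean the class of direct summands of finite direct sums of copies of $M$.
Representations of $p$-adic groups are smooth and complex, and a \textit{constituent} is an irreducible subquotient.

\section{Stratifying chains of ideals}\label{Section:chains}

The material of this section is a variation on the theory of stratified algebras \cite{CPS,Kl}.
We include proofs, because the ideals that we meet are not given by idempotent elements.

A ring homomorphism $B\to C$ is a \textit{homological epimorphism} if the multiplication $C\otimes^{\mathbf{L}}_BC\to C$ is an isomorphism, or equivalently if the restriction $D(C)\to D(B)$ is fully faithful \cite{GL}.
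In this case a $B$-module has at most one compatible $C$-module structure, every $B$-linear map between $C$-modules is $C$-linear, and $V\cong C\otimes_BV$ for every $C$-module $V$.

\begin{DefS}\normalfont
A chain of ideals $B=I_0\supseteq\cdots\supseteq I_l=\{0\}$ is \textit{stratifying} if each $I_{k-1}/I_k$ is an idempotent ideal of $B/I_k$, which is finitely generated and projective both as a left and as a right $B/I_k$-module.
\end{DefS}

\begin{LemS}\label{Lem:layer}
Let $J\subseteq B$ be an idempotent ideal which is finitely generated and projective on both sides.
Set $E=\End_{B^{\op}}(J)$, and let $\phi\colon B\to E$ be given by left multiplication.\\
{\normalfont(i)} As left $B$-modules, we have $\add E=\add J$. In particular, $E$ is projective and $JE=E$.\\
{\normalfont(ii)} Both $B\to B/J$ and $\phi$ are homological epimorphisms.\\
{\normalfont(iii)} The Serre quotient of $B\Mod$ by $(B/J)\Mod$ is equivalent to $E\Mod$.
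\end{LemS}

\begin{proof}
(i) The right module $J$ is finitely generated and projective.
Hence $J^*=\Hom_{B^{\op}}(J,B)$ is a finitely generated projective left module, and $E\cong J\otimes_BJ^*\in\add J$.
Conversely, $J$ is a finitely generated left $E$-module, so there is a surjection $E^n\to J$.
It splits over $B$, because $J$ is a projective left $B$-module.

(ii) For $B\to B/J$, use the projective resolution $J\to B$ of $B/J$ and the equality $(B/J)\otimes_BJ=J/J^2=0$.
For $\epsilon\in E$ and $j\in J$ we have $\epsilon\,\phi(j)=\phi(\epsilon(j))$, so the right module $E/\phi(B)$ is killed by $J$.
As $JE=E$, we obtain $(E/\phi(B))\otimes_BE=0$.
Hence $\epsilon\mapsto1\otimes\epsilon$ maps $E$ onto $E\otimes_BE$, and the multiplication is its inverse.
The higher Tor groups vanish by (i).

(iii) The module $E$ is finitely generated and projective, and $\End_B(E)^{\op}=E$ by (ii).
Thus $\Hom_B(E,-)$ identifies $E\Mod$ with the quotient of $B\Mod$ by the kernel of this functor.
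By (i), the kernel consists of the modules killed by $J$.
\end{proof}

An \textit{additive invariant} is a functor from small dg categories to an additive category which inverts Morita equivalences and sends semiorthogonal decompositions to direct sums \cite{Ta}.
Examples are the algebraic $K$-groups, Hochschild homology and cyclic homology.
Its value on an algebra $B$ means its value on $\Perf(B)$.

\begin{PropS}\label{Prop:SOD}
Let $\{I_k\}$ be a stratifying chain in a $\C$-algebra $B$, and set $E_k=\End_{B^{\op}}(I_{k-1}/I_k)$.\\
{\normalfont(i)} The maps $B\to B/I_k$ and $B\to E_k$ are homological epimorphisms.\\
{\normalfont(ii)} The restriction functors give a semiorthogonal decomposition
\[ \Perf(B)=\langle\Perf(E_1),\ldots,\Perf(E_l)\rangle,
\]
in which there are no nonzero morphisms from the $k$-th term to the $j$-th term for $j<k$.\\
{\normalfont(iii)} The map $B\to\prod_kE_k$ induces an isomorphism on every additive invariant.
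\end{PropS}

\begin{proof}
Assertion (i) follows from Lemma \ref{Lem:layer} (ii) by composition.
By downward induction on $k$, the module $B/I_k$ is perfect over $B$.
Hence so is $E_k$, by Lemma \ref{Lem:layer} (i).
Let $j<k$ and $V\in D(E_j)$.
Then $V$ is a complex of modules killed by $I_{k-1}$, while $E_k$ is projective over $B/I_k$ and $I_{k-1}E_k=E_k$.
Therefore
\begin{equation}\label{eq:semiorth}
\RHom_B(E_k,V)=\RHom_{B/I_k}(E_k,V)=0.
\end{equation}
A finitely generated projective $B$-module $P$ is filtered by the modules $I_{k-1}P/I_kP\in\add E_k$, which are projective $E_k$-modules by (i).
This proves (ii).

Let $U$ be an additive invariant.
By (ii), restriction gives an isomorphism $\bigoplus_kU(E_k)\to U(B)$.
Compose it with the map $U(B)\to\bigoplus_jU(E_j)$ in (iii).
The $(j,k)$-entry of the composite is induced by the functor $E_j\otimes^{\mathbf{L}}_B-$ on $\Perf(E_k)$.
This functor is the identity for $j=k$ by (i), and it is zero for $j<k$ by (\ref{eq:semiorth}) and adjunction.
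So the composite is unitriangular, and (iii) follows.
\end{proof}

Next let $A$ be a module-finite algebra over a complete Noetherian local $\C$-algebra with residue field $\C$.
It has finitely many simple modules $\pi$, and they have projective covers $P(\pi)$.
Suppose that each $\pi$ is given an \textit{index} $\kappa(\pi)\in\{1,\ldots,l\}$.
Choose an idempotent $e_k\in A$ which acts by $1$ on the simple modules of index $>k$ and by $0$ on the others, and set $N_k=Ae_kA$.
A finitely generated module is killed by $N_k$ if and only if all its simple subquotients have index $\leq k$.
Hence $N_k$ does not depend on the choice of $e_k$, and $A=N_0\supseteq\cdots\supseteq N_l=\{0\}$.
Set
\begin{equation}\label{eq:Delta}
\Delta(\pi)=P(\pi)/N_{\kappa(\pi)}P(\pi).
\end{equation}
By considering the kernel of a projective cover, we see the following.
\begin{itemize}
\item[$(*)$] A finitely generated $A/N_k$-module $M$ is projective over $A/N_k$ if $\Ext^1_A(M,\pi)=0$ for all $\pi$ of index $\leq k$.
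\end{itemize}

\begin{PropS}\label{Prop:flag}
Assume that each simple module $\pi$ embeds in a finite-dimensional module $\bar\nabla(\pi)$, that all composition factors of $\bar\nabla(\pi)/\pi$ have index $<\kappa(\pi)$, and that
\begin{equation}\label{eq:orth}
\Ext^i_A\big(\Delta(\pi),\bar\nabla(\pi')\big)=\begin{cases}\C&\text{if $i=0$ and $\pi\cong\pi'$},\\0&\text{otherwise}.\end{cases}
\end{equation}
Then for any finitely generated projective module $P$, the quotient $N_{k-1}P/N_kP$ is a direct sum of modules $\Delta(\pi)$ with $\kappa(\pi)=k$.
The multiplicity of $\Delta(\pi)$ is $\dim\Hom_A(P,\bar\nabla(\pi))$.
\end{PropS}

\begin{proof}
Set $M_k=N_kP$. All simple quotients of $M_k$ have index $>k$.
We show by induction on $k$ that $\Ext^i_A(M_k,\bar\nabla(\pi))=0$ for all $i>0$ and all $\pi$, and that $M_{k-1}/M_k$ has the stated form.
The vanishing is clear for $M_0=P$. Assume it for $M_{k-1}$, and let $\kappa(\pi)\leq k$.
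Since $\Hom_A(M_{k-1},\bar\nabla(\pi)/\pi)=0$, we have $\Ext^1_A(M_{k-1},\pi)=0$.
Since $\Hom_A(M_k,\pi)=0$, this gives $\Ext^1_A(M_{k-1}/M_k,\pi)=0$.
By $(*)$, the module $M_{k-1}/M_k$ is projective over $A/N_k$.
Its simple quotients have index $k$, so it is a direct sum of modules $\Delta(\pi)$ of index $k$.
Now (\ref{eq:orth}) and the long exact sequence give the vanishing for $M_k$.
The multiplicities are found by applying $\Hom_A(-,\bar\nabla(\pi))$ to the filtration $\{M_k\}$.
\end{proof}

\section{Representations of reductive $p$-adic groups}\label{Section:groups}

\subsection{Parabolic functors and exponents}

Let $G$ be the group of points of a connected reductive group over a non-archimedean local field of any characteristic.
Fix a maximal split torus $S_0$, with Weyl group $W$.
All parabolic and Levi subgroups are assumed to contain $S_0$, and $\bar P$ denotes the opposite of $P$.
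Fix a $W$-invariant inner product on $\fa^*=X^*(S_0)\otimes\R$.
For a Levi subgroup $M$, the space $\fa_M^*=X^*(M)\otimes\R$ is the orthogonal complement in $\fa^*$ of the roots of $M$.
Let $S_M$ be the split center of $M$, let $M^1$ be the subgroup generated by the compact subgroups of $M$, and set $\cO_M=\C[M/M^1]$.
This is the coordinate ring of the torus $X(M)$ of unramified characters.

Each $\nu\in\fa_M^*$ defines a positive character $\chi_\nu\in X(M)$.
The \textit{exponent} $\re\sigma\in\fa_M^*$ of an irreducible representation $\sigma$ of $M$ is the element such that $\sigma\chi_{-\re\sigma}$ has a unitary central character.
A representation $V$ of $M$ of finite length decomposes as $\bigoplus_\mu V_{[\mu]}$, where all constituents of $V_{[\mu]}$ have exponent $\mu$.
We call $V$ \textit{$\nu$-tempered} if all constituents of $V\chi_{-\nu}$ are tempered.

Let $i_P=i_P^G$ and $r_P=r_P^G$ be the normalized induction and Jacquet functors for a parabolic subgroup $P$ with Levi factor $M$.
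They are exact and preserve finite length.
We use the following standard facts; see \cite{Re}.
Frobenius reciprocity and Bernstein's second adjointness give
\begin{equation}\label{eq:adjoint}
\Ext^i_G(V,i_P\sigma)\cong\Ext^i_M(r_PV,\sigma),\qquad\Ext^i_G(i_P\sigma,V)\cong\Ext^i_M(\sigma,r_{\bar P}V).
\end{equation}
If $P'$ has Levi factor $M'$, then by the geometric lemma \cite{BZ} the representation $r_{P'}i_P\sigma$ has a filtration with subquotients
\begin{equation}\label{eq:geometric}
i^{M'}_{M'\cap wP}\;r^{wM}_{wM\cap P'}(w\sigma),\qquad w\in W_{M'}\backslash W/W_M,
\end{equation}
where $wP$ and $wM$ denote conjugates.
For $\sigma$ of finite length, the composition factors of $i_P\sigma$ and their multiplicities depend only on the conjugacy class of $(M,\sigma)$ \cite{BDK}.

\subsection{Tempered representations}

Square-integrable representations are understood to be irreducible and unitary, and square-integrable modulo the center.
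The following results are due to Casselman and Harish-Chandra.

\begin{Thm}[{\cite[Sections III.2--III.4 and IV.2]{Wa}}]\label{Thm:tempered}
Let $M$ be a Levi subgroup, and let $R$ be a parabolic subgroup of $M$ with Levi factor $L$.\\
{\normalfont(i)} Let $\tau$ be an irreducible tempered representation of $M$.
Every exponent of $r^M_R\tau$ is a nonnegative combination of the projections to $\fa_L^*$ of the roots in the unipotent radical of $R$.
Moreover, $(r_R^M\tau)_{[0]}$ is $0$-tempered.\\
{\normalfont(ii)} If $\delta$ is a square-integrable representation of $L$, then $i_R^M\delta$ is semisimple and tempered, and $i^M_R(\delta\chi)$ is irreducible for some $\chi\in X(L)$.\\
{\normalfont(iii)} Every irreducible tempered representation of $M$ is a summand of a representation $i_R^M\delta$ as in {\normalfont(ii)}, and it determines $(L,\delta)$ up to conjugation in $M$.
\end{Thm}

\begin{Thm}[\cite{Me}; see also \cite{OS}]\label{Thm:Meyer}
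Let $\delta$ be a square-integrable representation of $L$, and let $\tau$ be an irreducible tempered representation with the same central character $\omega$.
Then $\Ext^i(\delta,\tau)=0$ for $i>0$ in the category of representations of $L$ with central character $\omega$.
\end{Thm}

A \textit{discrete pair} $(L,\delta)$ consists of a Levi subgroup $L$ and an unramified twist $\delta$ of a square-integrable representation of $L$.
We let $L$ act on $\cO_L$ by multiplication.

\begin{Cor}\label{Cor:Meyer}
If $(L,\delta)$ is a discrete pair and $Y$ is a $\nu$-tempered representation of $L$, then $\Ext^i_L(\delta\otimes\cO_L,Y)=0$ for $i>0$.
\end{Cor}

\begin{proof}
We may assume that $Y$ is irreducible.
Since $\delta\otimes\cO_L$ is compactly induced from $\delta|_{L^1}$, the group in question is $\Ext^i_{L^1}(\delta,Y)$.
It is unchanged by unramified twists of $\delta$ and of $Y$.
Choose a lattice $\Lambda\subseteq S_L$ such that $\Lambda\times L^1$ has finite index in $L$.
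After twisting, $\delta$ is square-integrable, $Y$ is tempered, and $\Lambda$ acts trivially on both.
Then
\[ \Ext^i_{L^1}(\delta,Y)=\bigoplus_\chi\Ext^i_{L/\Lambda}(\delta\chi,Y),
\]
where $\chi$ runs over the characters of the finite group $L/\Lambda L^1$.
The group $L/\Lambda$ has compact center, so its representations decompose according to central characters.
Now apply Theorem \ref{Thm:Meyer}.
\end{proof}

\subsection{The Langlands classification}

For $\nu\in\fa^*$, let $P_\nu$ be the parabolic subgroup whose roots are those $\alpha$ with $(\alpha,\nu)\geq0$, and let $M_\nu$ be its Levi factor.
Then $\nu\in\fa^*_{M_\nu}$ and $\bar P_\nu=P_{-\nu}$.
For $V$ of finite length, set
\[ r_\nu V=(r_{P_{-\nu}}V)_{[\nu]}.
\]
This is an exact functor, and $r_{w\nu}V\cong w(r_\nu V)$ for $w\in W$.

We recall the Langlands classification \cite[Chapter XI]{BW}, \cite[Section VII.4]{Re}.
If $\tau$ is an irreducible $\nu$-tempered representation of $M_\nu$, then $i_{P_\nu}\tau$ has a unique irreducible quotient $\pi$.
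Every irreducible representation $\pi$ of $G$ arises in this way, from a pair $(\nu,\tau)$ which is unique up to $W$.
We set
\[ \bar\Delta(\pi)=i_{P_\nu}\tau,\qquad\bar\nabla(\pi)=i_{P_{-\nu}}\tau,\qquad\|\pi\|=\|\nu\|.
\]
Thus $\bar\Delta(\pi)$ is the Langlands standard module.

Let $(L,\delta)$ be a discrete pair and $\nu=\re\delta$, so that $L\subseteq M_\nu$.
A parabolic subgroup $Q$ with Levi factor $L$ is \textit{adapted to} $\delta$ if $Q\subseteq P_\nu$.
Such a subgroup always exists.
For adapted $Q$, the representation $T(\delta)=i^{M_\nu}_{Q\cap M_\nu}\delta$ is semisimple and $\nu$-tempered, and $i_Q\delta=i_{P_\nu}T(\delta)$.
By Theorem \ref{Thm:tempered} (iii), for each irreducible $\pi$ there is a unique conjugacy class $\xi(\pi)=[L,\delta]$ of discrete pairs such that $\tau$ is a summand of $T(\delta)$, up to conjugation.
So for adapted $Q$,
\begin{equation}\label{eq:decomposition}
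i_Q\delta\cong\bigoplus_{\xi(\pi)=[L,\delta]}\bar\Delta(\pi)^{\oplus n_\pi}\quad\text{with all }n_\pi>0.
\end{equation}

The next two lemmas are forms of well-known estimates of Langlands; compare \cite[Chapter XI]{BW}.

\begin{Lem}\label{Lem:exponent}
Let $\sigma$ be a $\nu$-tempered representation of $M_\nu$.
Then $r_\nu i_{P_\nu}\sigma\cong\sigma$.
If $\|\mu\|\geq\|\nu\|$ and $\mu\notin W\nu$, then $r_\mu i_{P_\nu}\sigma=0$.
\end{Lem}

\begin{proof}
Let $\|\mu\|\geq\|\nu\|$, and apply (\ref{eq:geometric}) with $P=P_\nu$ and $P'=P_{-\mu}$.
Suppose that the subquotient indexed by $w$ has the exponent $\mu$.
By Theorem \ref{Thm:tempered} (i), $\mu$ is the projection to $\fa^*_{M_\mu}$ of $w\nu+\zeta$, where $\zeta$ is a nonnegative combination of roots $\alpha$ with $(\alpha,\mu)<0$.
Hence $\|\mu\|^2\leq(\mu,w\nu)$, and
\[ \|\mu-w\nu\|^2\leq\|\nu\|^2-\|\mu\|^2\leq0.
\]
So $\mu=w\nu$.
If $\mu=\nu$, then $w\in W_{M_\nu}$, and this double coset contributes $\sigma$.
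\end{proof}

\begin{Lem}\label{Lem:constituents}
Let $\pi$ be the irreducible representation attached to $(\nu,\tau)$.\\
{\normalfont(i)} We have $r_\nu\pi\cong\tau$, and $r_\mu\pi=0$ if $\|\mu\|\geq\|\nu\|$ and $\mu\notin W\nu$.\\
{\normalfont(ii)} The representation $\pi$ embeds in $\bar\nabla(\pi)$.
It occurs once in $\bar\Delta(\pi)$ and in $\bar\nabla(\pi)$, and their other constituents $\pi'$ satisfy $\|\pi'\|<\|\pi\|$.\\
{\normalfont(iii)} Let $(L,\delta)$ be a discrete pair, and let $Q$ be any parabolic subgroup with Levi factor $L$.
Each constituent $\pi'$ of $i_Q\delta$ satisfies $\xi(\pi')=[L,\delta]$ or $\|\pi'\|<\|\re\delta\|$.\\
{\normalfont(iv)} If $\xi(\pi)=[L,\delta]$, then the contragredient satisfies $\xi(\pi^\vee)=[L,\delta^\vee]$.
\end{Lem}

\begin{proof}
By second adjointness, $\tau$ embeds in $r_\nu\pi$.
So (i) follows from Lemma \ref{Lem:exponent} and exactness.
The projection $r_{P_{-\nu}}\pi\to\tau$ gives the embedding in (ii).
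Every composition factor $\pi'$ of the kernel of $\bar\Delta(\pi)\to\pi$ has $r_\mu\pi'=0$ whenever $\|\mu\|\geq\|\nu\|$.
Hence $\|\pi'\|<\|\nu\|$, by (i) applied to $\pi'$.
Since composition factors do not depend on the parabolic subgroup, this proves (ii), and with (\ref{eq:decomposition}) also (iii).
Finally, $\pi^\vee$ is a constituent of $i_Q\delta^\vee$, so $\|\pi^\vee\|\leq\|\pi\|$ by (iii).
By symmetry equality holds, and (iii) gives (iv).
\end{proof}

\subsection{Bernstein blocks}

From now on we fix a Bernstein block $\cR$ of $G$, with center $Z$.
Choose a compact open subgroup $K$ such that $V\mapsto V^K$ is an equivalence from $\cR$ to $\cH\Mod$, where $\cH$ is the corresponding factor of the Hecke algebra of $(G,K)$.
We identify the two categories.
The algebra $Z$ is finitely generated, its maximal ideals are the cuspidal supports occurring in $\cR$, and $\cH$ is a finitely generated $Z$-module \cite{Ber}.
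The global dimension of $\cH$ is finite \cite{Ber2}.

The discrete pairs $(L,\delta)$ with $i_Q\delta\in\cR$ fall into finitely many classes $\fd_1,\ldots,\fd_l$ up to conjugation and unramified twist \cite[Section VIII.1]{Wa}.
If $\delta$ has cuspidal support $(M,\rho)$, then $\re\delta$ is the orthogonal projection of $\re\rho$ to $\fa_L^*$.
Hence
\begin{equation}\label{eq:a}
a(\fd)=\|\re\rho-\re\delta\|^2=\|\re\rho\|^2-\|\re\delta\|^2
\end{equation}
depends only on the class $\fd$ of $(L,\delta)$.
We fix a numbering such that
\[ a(\fd_1)\geq a(\fd_2)\geq\cdots\geq a(\fd_l).
\]
Define the \textit{index} of an irreducible representation $\pi\in\cR$ by setting $\kappa(\pi)=k$ if $\xi(\pi)$ belongs to $\fd_k$.
By (\ref{eq:a}), the number $a(\fd_{\kappa(\pi)})+\|\pi\|^2$ depends only on the cuspidal support of $\pi$.
So for $\pi$ and $\pi'$ with the same cuspidal support,
\begin{equation}\label{eq:order}
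\|\pi'\|<\|\pi\|\ \Longrightarrow\ \kappa(\pi')<\kappa(\pi).
\end{equation}

\begin{Rem}\normalfont\label{Rem:right}
Inversion in $G$ identifies $\cH^{\op}$ with the algebra attached to the contragredient block, and the simple right module $(\pi^K)^*$ corresponds to $\pi^\vee$.
Since $a(\fd^\vee)=a(\fd)$, we may number the classes of that block as $\fd_1^\vee,\ldots,\fd_l^\vee$.
Then indices are preserved, by Lemma \ref{Lem:constituents} (iv).
Therefore each result of the next section has a version for right modules.
\end{Rem}

\section{Deformed standard modules}\label{Section:standard}

\subsection{Induced families}

Let $(L,\delta)$ be a discrete pair in one of the classes $\fd_k$, and let $Q$ be a parabolic subgroup with Levi factor $L$.
Set
\[ \bV(Q,\delta)=i_Q(\delta\otimes\cO_L).
\]
Its $K$-fixed vectors form an $(\cH,\cO_L)$-bimodule, which is free of finite rank over $\cO_L$ and has the fiber $i_Q(\delta\chi)$ at $\chi\in X(L)$.
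The center acts through a homomorphism $Z\to\cO_L$.
This homomorphism is finite, because it corresponds to the map sending $\chi$ to the cuspidal support of $\delta\chi$.

\begin{Lem}\label{Lem:generic}
For any field $\bK\supseteq\cO_L$, the image of $\cH$ spans the algebra $\End_{\bK}(\bV(Q,\delta)\otimes_{\cO_L}\bK)$ over $\bK$.
\end{Lem}

\begin{proof}
By Theorem \ref{Thm:tempered} (ii) and Burnside's theorem, the map $\cH\otimes\cO_L\to\End_{\cO_L}\bV(Q,\delta)$ is surjective at some closed point.
Hence it is surjective at the generic point.
\end{proof}

Let $\wh\cO_L$ be the completion of $\cO_L$ at the trivial character, and set
\[ \Delta(Q,\delta)=\bV(Q,\delta)\otimes_{\cO_L}\wh\cO_L.
\]
Fix a maximal ideal $\fm\subseteq Z$.
For a finitely generated $Z$-module $M$, we denote its $\fm$-adic completion by $\wh M$.
We say that $(L,\delta)$ \textit{lies over} $\fm$ if $\fm$ is its cuspidal support.
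In this case $\Delta(Q,\delta)$ is a finitely generated $\wh\cH$-module.
In general we have
\begin{equation}\label{eq:completion}
\wh{\bV(Q,\delta)}=\bigoplus_\chi\Delta(Q,\delta\chi),
\end{equation}
where $\chi\in X(L)$ runs over the characters such that $(L,\delta\chi)$ lies over $\fm$.
By flatness, $\Ext^i_{\wh\cH}(\wh M,V)=\Ext^i_{\cH}(M,V)$ for $M\in\cH\fg$ and any $\wh\cH$-module $V$.

We use the notation of Section \ref{Section:chains} for the algebra $A=\wh\cH$ and the index $\kappa$.
This defines the ideals $N_k\subseteq\wh\cH$ and the modules $\Delta(\pi)$.
If $(L,\delta)\in\fd_k$ lies over $\fm$, then $e_k$ kills $i_Q\delta$, by Lemma \ref{Lem:constituents} (iii) and (\ref{eq:order}).
By Nakayama's lemma,
\begin{equation}\label{eq:killed}
N_k\,\Delta(Q,\delta)=0\quad\text{for every }Q.
\end{equation}

\subsection{BGG reciprocity}

\begin{Prop}\label{Prop:acyclic}
Suppose that $(L,\delta)\in\fd_k$ lies over $\fm$, and that $Q$ is adapted to $\delta$.\\
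{\normalfont(i)} If $\pi$ is a simple $\wh\cH$-module with $\|\pi\|\leq\|\re\delta\|$, then $\Ext^i_{\wh\cH}(\Delta(Q,\delta),\pi)=0$ for $i>0$.\\
{\normalfont(ii)} We have $\Delta(Q,\delta)\cong\bigoplus_{\xi(\pi)=[L,\delta]}\Delta(\pi)^{\oplus m_\pi}$ with all $m_\pi>0$.
\end{Prop}

\begin{proof}
(i) Set $\nu=\re\delta$.
By (\ref{eq:completion}) and (\ref{eq:adjoint}), the group in question is the generalized eigenspace at the trivial character of the finite-dimensional $\cO_L$-module
\[ \Ext^i_G(\bV(Q,\delta),\pi)\cong\bigoplus_\mu\Ext^i_L\big(\delta\otimes\cO_L,(r_{\bar Q}\pi)_{[\mu]}\big).
\]
An element $s\in S_L$ acts on these groups in the same way through either argument.
On our generalized eigenspace, its only eigenvalue is the scalar by which it acts on $\delta$.
So only $\mu=\nu$ contributes.
Since $\bar Q\subseteq P_{-\nu}$, we have
\[ (r_{\bar Q}\pi)_{[\nu]}=\big(r^{M_\nu}_{\bar Q\cap M_\nu}\,r_\nu\pi\big)_{[\nu]}.
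\]
By Lemma \ref{Lem:constituents} (i), the representation $r_\nu\pi$ is zero or $\nu$-tempered.
Hence $(r_{\bar Q}\pi)_{[\nu]}$ is $\nu$-tempered by Theorem \ref{Thm:tempered} (i), and Corollary \ref{Cor:Meyer} gives the vanishing.

(ii) By (\ref{eq:order}), assertion (i) applies to every $\pi$ of index $\leq k$.
So $\Delta(Q,\delta)$ is a projective $\wh\cH/N_k$-module, by (\ref{eq:killed}) and $(*)$.
For simple $\pi$, the finite-dimensional $\wh\cO_L$-module $\Hom(\Delta(Q,\delta),\pi)$ is nonzero if and only if its socle $\Hom(i_Q\delta,\pi)$ is nonzero.
By (\ref{eq:decomposition}), this means that $\xi(\pi)=[L,\delta]$.
\end{proof}

In particular, $\Delta(\pi)$ does not depend on the numbering of the classes $\fd_k$.
We call it the \textit{deformed standard module} of $\pi$.

\begin{Prop}\label{Prop:orth}
The orthogonality relations {\normalfont(\ref{eq:orth})} hold for $A=\wh\cH$.
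\end{Prop}

\begin{proof}
First let $\|\pi'\|\leq\|\pi\|$.
By Proposition \ref{Prop:acyclic} and Lemma \ref{Lem:constituents} (ii), the module $\Delta(\pi)$ has no higher extensions with any constituent of $\bar\nabla(\pi')$.
So the higher Ext groups vanish, and the dimension of the Hom space is the multiplicity $[\bar\nabla(\pi'):\pi]$.
This is $1$ if $\pi\cong\pi'$, and $0$ otherwise.

Next let $\|\pi'\|>\|\pi\|$, with $\pi'$ attached to $(\nu',\tau')$.
Write $\xi(\pi)=[L,\delta]$, and take $Q$ adapted to $\delta$.
By (\ref{eq:adjoint}) and Lemma \ref{Lem:exponent},
\[ \Ext^*_G\big(i_Q\delta,\bar\nabla(\pi')\big)\cong\Ext^*_{M_{\nu'}}\big(r_{\nu'}i_Q\delta,\tau'\big)=0.
\]
Let $x_1,\ldots,x_n$ be a regular system of parameters of $\wh\cO_L$.
Let $\Delta_j$ be the quotient of $\Delta(Q,\delta)$ by $x_1,\ldots,x_j$, so that $\Delta_n=i_Q\delta$.
If $\Ext^*(\Delta_j,\bar\nabla(\pi'))=0$, then $x_j$ acts bijectively on each finite-dimensional $\wh\cO_L$-module $\Ext^i(\Delta_{j-1},\bar\nabla(\pi'))$.
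These modules then vanish by Nakayama's lemma.
By downward induction we obtain $\Ext^*(\Delta(Q,\delta),\bar\nabla(\pi'))=0$, and $\Delta(\pi)$ is a summand of $\Delta(Q,\delta)$.
\end{proof}

\begin{Thm}\label{Thm:BGG}
{\normalfont(i)} Each indecomposable projective $\wh\cH$-module $P(\pi')$ has a finite filtration by deformed standard modules, and
\[ \big(P(\pi'):\Delta(\pi)\big)=\big[\bar\Delta(\pi):\pi'\big].
\]
{\normalfont(ii)} The left module $N_{k-1}/N_k$ is a direct sum of the modules $\Delta(\pi)$ with $\kappa(\pi)=k$, and each of them occurs.
The chain $\{N_k\}$ is stratifying.
\end{Thm}

\begin{proof}
The hypotheses of Proposition \ref{Prop:flag} hold by Lemma \ref{Lem:constituents} (ii), (\ref{eq:order}) and Proposition \ref{Prop:orth}.
Moreover,
\[ \dim\Hom\big(P(\pi'),\bar\nabla(\pi)\big)=[\bar\nabla(\pi):\pi']=[\bar\Delta(\pi):\pi'].
\]
This gives (i) and the first assertion of (ii).
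The ideals $N_k$ are idempotent by definition.
The layer $N_{k-1}/N_k$ is projective over $\wh\cH/N_k$ on the left by (\ref{eq:Delta}), and on the right by Remark \ref{Rem:right}.
\end{proof}

\begin{Lem}\label{Lem:nosub}
Neither as a left nor as a right module does $N_{k-1}/N_k$ have a nonzero submodule killed by $N_{k-1}$.
\end{Lem}

\begin{proof}
By Remark \ref{Rem:right}, it is enough to treat left modules.
By Theorem \ref{Thm:BGG} and Proposition \ref{Prop:acyclic}, we may replace $N_{k-1}/N_k$ by $\Delta=\Delta(Q,\delta)$, where $(L,\delta)\in\fd_k$ and $Q$ is adapted.
Let $\bK$ be the fraction field of $\wh\cO_L$.
By Lemma \ref{Lem:generic}, a nonzero submodule of $\Delta$ spans $\Delta\otimes\bK$ over $\bK$.
If $N_{k-1}$ killed this submodule, it would kill $\Delta$.
But $\Delta$ has a simple quotient of index $k$.
\end{proof}

\section{Endomorphism algebra of $I_{k-1}/I_k$}

\subsection{The asymptotic Hecke algebra}\label{Subsection:J}

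Consider families $\eta=(\eta_\pi)$ with $\eta_\pi\in\End_\C(\pi^K)$, indexed by the irreducible tempered representations $\pi\in\cR$.
Such a family acts on every finite direct sum of these representations, and it commutes with all $G$-homomorphisms between such sums.

\begin{Def}[\cite{BK}]\normalfont\label{Def:J}
The \textit{asymptotic Hecke algebra} $\cJ$ of the block consists of the families $\eta$ with the following property.
Let $(L,\delta)$ be a discrete pair of the block with $\delta$ unitary, and let $Q$ be any parabolic subgroup with Levi factor $L$.
Then the operators by which $\eta$ acts on $i_Q(\delta\chi)$, for unitary $\chi\in X(L)$, are the values of a rational section of $\End_{\cO_L}\bV(Q,\delta)$.
This section is regular at every $\chi\in X(L)$ such that $Q$ is adapted to $\delta\chi$.
\end{Def}

The rational section is unique, because the unitary characters are Zariski dense.
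Every $Q$ is adapted at the unitary characters.
By Theorem \ref{Thm:tempered} (iii), we have $\cJ=\cJ_1\times\cdots\times\cJ_l$, where $\cJ_k$ consists of the families supported on the tempered representations of index $k$.
There is an obvious homomorphism $\cH\to\cJ$.

\begin{Rem}\normalfont
In \cite{BK} the condition is imposed on the families induced from all tempered representations of Levi subgroups.
This is equivalent to the above by induction in stages.
The opposite choice of chamber also appears in the literature.
The identification in Remark \ref{Rem:right} exchanges the two choices, and exchanges left and right in the results below.
\end{Rem}

\subsection{Main theorem and corollaries}\label{Subsection:main}

Let $I_k\subseteq\cH$ be the common annihilator of the representations $i_Q\delta$, where $(L,\delta)$ runs over $\fd_1\cup\cdots\cup\fd_k$ and $Q$ runs over the parabolic subgroups with Levi factor $L$.
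We have $I_0=\cH$.
Set
\[ \bE_k=\End_{\cH^{\op}}(I_{k-1}/I_k),
\]
and let $\phi_k\colon\cH\to\bE_k$ be given by left multiplication.
The algebra $\bE_k$ is finite over $Z$, and its formation commutes with completion.
Everything below rests on the following proposition, whose proof is postponed to Subsection \ref{Subsection:proof}.

\begin{Prop}\label{Prop:key}
{\normalfont(i)} For every maximal ideal $\fm\subseteq Z$, we have $\wh I_k=N_k$.\\
{\normalfont(ii)} There is an algebra isomorphism $\bE_k\cong\cJ_k$ compatible with the homomorphisms from $\cH$.
\end{Prop}

Let $\cR_k\subseteq\cR$ be the Serre subcategory of representations all of whose constituents have index $\leq k$.

\begin{Thm}\label{Thm:main}
Let $\cR$ be any Bernstein block of $G$.\\
{\normalfont(i)} The chain $\cH=I_0\supseteq\cdots\supseteq I_l=\{0\}$ is stratifying, and $\End_{\cH^{\op}}(I_{k-1}/I_k)\cong\cJ_k$.\\
{\normalfont(ii)} We have $\cR_k=(\cH/I_k)\Mod$, and the functor $D(\cR_k)\to D(\cR)$ is fully faithful.
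The Serre quotient $\cR_k/\cR_{k-1}$ is equivalent to $\cJ_k\Mod$.\\
{\normalfont(iii)} The algebra $\cJ_k$ is finite over $Z$ and has finite global dimension.
The restriction $D(\cJ_k)\to D(\cR)$ is fully faithful, and there is a semiorthogonal decomposition
\[ D^b(\cH\fg)=\big\langle D^b(\cJ_1\fg),\ldots,D^b(\cJ_l\fg)\big\rangle.
\]
\end{Thm}

\begin{proof}
Vanishing, idempotence and projectivity can all be tested on the completions at maximal ideals of $Z$.
So the chain is stratifying by Proposition \ref{Prop:key} (i) and Theorem \ref{Thm:BGG}.
The rest of (i) is Proposition \ref{Prop:key} (ii).

Every $\cH/I_k$-module lies in $\cR_k$, because a simple module killed by $N_k$ has index $\leq k$.
Conversely, let $M\in\cR_k$ be finitely generated.
For each $\fm$, the ideal $N_k$ kills all $M/\fm^nM$, and hence it kills $\wh M$.
So $I_kM=0$, and the same follows for arbitrary $M\in\cR_k$.
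The other assertions of (ii) follow from Proposition \ref{Prop:SOD} (i) and Lemma \ref{Lem:layer} (iii).

By Proposition \ref{Prop:SOD} (i), Ext groups over $\cJ_k$ agree with those over $\cH$.
Hence $\cJ_k$ has finite global dimension.
For both algebras, the perfect complexes are therefore the bounded complexes of finitely generated modules.
Now (iii) follows from Proposition \ref{Prop:SOD} (ii).
\end{proof}

\begin{Cor}\label{Cor:K}
The homomorphism $\cH\to\cJ$ induces an isomorphism on every additive invariant.
In particular, $K_i(\cH)\cong\bigoplus_kK_i(\cJ_k)$ for all $i$.
\end{Cor}

\begin{proof}
Combine Theorem \ref{Thm:main} (i) with Proposition \ref{Prop:SOD} (iii).
\end{proof}

For Hochschild homology this is the comparison treated in \cite{Su}.

Next we relate our stratification to the axioms of Kleshchev \cite{Kl}; for their completed form see \cite[Section 4]{Fu}.
Order the simple $\wh\cH$-modules by setting $\pi'<\pi$ if $\|\pi'\|<\|\pi\|$.
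The category $\wh\cH\fg$ is an \textit{affine highest weight category} with standard modules $\Delta(\pi)$ if the following conditions hold.
\begin{itemize}
\item[(a)] All simple subquotients of $\Delta(\pi)$ are $\leq\pi$, and the kernel of $P(\pi)\to\Delta(\pi)$ has a finite filtration by modules $\Delta(\pi')$ with $\pi'>\pi$.
\item[(b)] The ring $\End\Delta(\pi)$ is a ring of formal power series over $\C$, and $\Delta(\pi)$ is free of finite rank over it.
\end{itemize}

\begin{Cor}\label{Cor:hw}
{\normalfont(i)} The simple $\cJ_k$-modules, regarded as representations of $G$, are exactly the standard modules $\bar\Delta(\pi)$ with $\kappa(\pi)=k$.\\
{\normalfont(ii)} If $T(\delta)$ is irreducible for every discrete pair lying over $\fm$, then $\wh\cH\fg$ is an affine highest weight category.
\end{Cor}

\begin{proof}
(i) By Lemma \ref{Lem:layer} and Theorem \ref{Thm:BGG}, the indecomposable projective $\wh\cJ_k$-modules are the $\Delta(\pi)$ of index $k$.
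Modules over $\wh\cJ_k$ are closed under cokernels and direct summands in $\wh\cH\fg$.
So $i_Q\delta$ is such a module for $(L,\delta)\in\fd_k$ lying over $\fm$ and $Q$ adapted, and hence so is $\bar\Delta(\pi)$.
A nonzero $\cJ_k$-submodule $V\subseteq\bar\Delta(\pi)$ satisfies $I_{k-1}V=V$ by Lemma \ref{Lem:layer} (i), so it has a constituent of index $k$.
By Lemma \ref{Lem:constituents} (ii), $V$ is not contained in the maximal subrepresentation of $\bar\Delta(\pi)$.
Thus $\bar\Delta(\pi)$ is a simple $\cJ_k$-module.
It is a quotient of $\Delta(\pi)$, so every simple module arises in this way.

(ii) Let $\xi(\pi)=[L,\delta]\in\fd_k$, and take $Q$ adapted to $\delta$.
By assumption $i_Q\delta=\bar\Delta(\pi)$, and $\Delta(Q,\delta)$ is a direct sum of copies of $\Delta(\pi)$.
So (a) follows from Lemma \ref{Lem:constituents} (ii) and Theorem \ref{Thm:BGG}.
By (a), there are no nonzero maps between nonisomorphic deformed standard modules of the same index.
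Set $d=\dim\bar\Delta(\pi)^K$ and $B=(\End\Delta(\pi))^{\op}$.
By (i), the factor of $\wh\cJ_k$ belonging to $\pi$ is the matrix algebra $M_d(B)$, and $\Delta(\pi)\cong B^d$.
This factor acts faithfully and $\wh\cO_L$-linearly on $\Delta(Q,\delta)\cong\wh\cO_L^{\,d}$.
A diagonal matrix unit has image of rank one, so $B$ embeds in $\wh\cO_L$ and is commutative.
Finally,
\[ \Ext^i_B(\C,\C)\cong\Ext^i_G\big(\bar\Delta(\pi),\bar\Delta(\pi)\big)=0\quad\text{for large }i.
\]
So the complete local ring $B$ is regular, and (b) follows.
\end{proof}

\subsection{Proof of Proposition \ref{Prop:key}}\label{Subsection:proof}

\begin{proof}[Proof of Proposition \ref{Prop:key} {\normalfont(i)}]
An element of $\cH$ kills $\bV(Q,\delta)$ if and only if it kills all its fibers.
So $I_k$ is the annihilator of finitely many modules $\bV(Q,\delta)$, which are finite over $Z$.
By flatness and (\ref{eq:completion}), the ideal $\wh I_k$ is the common annihilator of the modules $\Delta(Q,\delta)$ with $(L,\delta)\in\fd_1\cup\cdots\cup\fd_k$ lying over $\fm$.
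Hence $N_k\subseteq\wh I_k$ by (\ref{eq:killed}).

We prove equality by induction on $k$, the case $k=0$ being trivial.
By the induction hypothesis, $\wh I_k/N_k$ is a right submodule of $N_{k-1}/N_k$.
The left module $N_{k-1}/N_k$ is a direct sum of summands of modules $\Delta(Q,\delta)$ with $(L,\delta)\in\fd_k$.
So it is killed by $\wh I_k$, which means that $\wh I_kN_{k-1}\subseteq N_k$.
Thus the right module $\wh I_k/N_k$ is killed by $N_{k-1}$, and it vanishes by Lemma \ref{Lem:nosub}.
\end{proof}

As we saw in the proof of Theorem \ref{Thm:main}, part (i) alone implies that $\{I_k\}$ is stratifying.
Hence $\phi_k$ is a homological epimorphism by Proposition \ref{Prop:SOD}.
Furthermore, Lemma \ref{Lem:layer} (i), Theorem \ref{Thm:BGG} and Proposition \ref{Prop:acyclic} show that, for every $\fm$,
\begin{equation}\label{eq:add}
\add\wh\bE_k=\add\big(\wh I_{k-1}/\wh I_k\big)=\add\Big(\bigoplus\Delta(Q,\delta)\Big)
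\end{equation}
as left $\wh\cH$-modules.
Here the sum is over the pairs $(L,\delta)\in\fd_k$ lying over $\fm$, with $Q$ adapted to $\delta$.
In particular, each of these $\Delta(Q,\delta)$ is an $\bE_k$-module in a unique way.

\begin{Lem}\label{Lem:iota}
There is an injective algebra homomorphism $\iota\colon\bE_k\to\cJ_k$ compatible with the homomorphisms from $\cH$.
\end{Lem}

\begin{proof}
Let $(L,\delta)\in\fd_k$ with $\delta$ unitary, and let $Q$ have Levi factor $L$.
Consider the map
\[ u\colon\bV(Q,\delta)\to\bE_k\otimes_\cH\bV(Q,\delta)
\]
of finitely generated $\cO_L$-modules.
If $Q$ is adapted to $\delta\chi$, then the completion of $u$ at $\chi$ is bijective, because $\Delta(Q,\delta\chi)$ is an $\bE_k$-module.
So $u$ is an isomorphism on a Zariski open set containing all such $\chi$.
On this open set, $\bE_k$ acts $\cO_L$-linearly on $\bV(Q,\delta)$ and extends the action of $\cH$.

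In particular, $\bE_k$ acts on $i_Q(\delta\chi)$ for unitary $\chi$.
Since $\phi_k$ is a homological epimorphism, these actions commute with all $G$-homomorphisms.
So they define a family $\iota(\epsilon)$ for each $\epsilon\in\bE_k$, and this family satisfies the condition of Definition \ref{Def:J}.
If $\iota(\epsilon)=0$, then the associated rational sections vanish.
Hence $\epsilon$ kills every $\Delta(Q,\delta)$ in (\ref{eq:add}).
It then kills $\wh\bE_k$ for every $\fm$, so $\epsilon=0$.
\end{proof}

\begin{Lem}\label{Lem:rational}
Let $\eta\in\cJ_k$ and $(L,\delta)\in\fd_k$.
There exist $h\in\cH$ and $z\in Z$ such that the image of $z$ in $\cO_L$ is nonzero and $z\eta=\iota\phi_k(h)$.
\end{Lem}

\begin{proof}
We may assume that $\delta$ is unitary.
Fix $Q$, and write $\bV=\bV(Q,\delta)$.
Let $Z_0$ be the image of $Z$ in $\cO_L$, and let $\bK_0\subseteq\bK$ be the fraction fields of $Z_0\subseteq\cO_L$.
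Since $\cO_L$ is finite over $Z_0$, we have
\[ V:=\bV\otimes_{\cO_L}\bK=\bV\otimes_{Z_0}\bK_0.
\]
The rational section attached to $\eta$ is an endomorphism $\eta_V$ of $V$.
Let $\Sigma$ be the image of $\cH\otimes_Z\bK_0$ in $\End_{\bK_0}V$.
By Lemma \ref{Lem:generic}, a nilpotent ideal of $\Sigma$ spans a nilpotent ideal of the simple algebra $\End_\bK V$, so it is zero.
Thus $\Sigma$ is semisimple, and it equals its double centralizer in $\End_{\bK_0}V$.
The centralizer of $\Sigma$ is spanned over $\bK_0$ by $\End_\cH\bV$.

We claim that $\eta_V$ commutes with every $t\in\End_\cH\bV$.
Choose a nonzero $y\in Z_0$ such that $y\eta_V$ preserves $\bV$ and $\cO_L[y^{-1}]$ is \'etale over $Z_0[y^{-1}]$.
Let $\chi$ be a unitary character with $y(\chi)\neq0$, and let $\fm$ be the cuspidal support of $\delta\chi$.
Then
\[ \bV/\fm\bV=\bigoplus_{\chi'}i_Q(\delta\chi'),
\]
where $\chi'$ runs over the characters such that $(L,\delta\chi')$ lies over $\fm$.
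By (\ref{eq:a}) we have $\|\re\chi'\|=\|\re\chi\|=0$, so every $\chi'$ is unitary.
Therefore $\bV/\fm\bV$ is semisimple and tempered.
The operator $y\eta_V$ acts on it as $y(\chi)\eta$, which commutes with the $G$-endomorphism induced by $t$.
So the image of the commutator $[y\eta_V,t]$ vanishes in the fiber of $\bV$ at $\chi$.
These characters $\chi$ are Zariski dense and $\bV$ is free over $\cO_L$, so the claim follows.

Hence $\eta_V\in\Sigma$.
This means that $z\eta_V$ agrees on $V$ with some $h\in\cH$, for some $z\in Z$ with nonzero image in $\cO_L$.
Evaluate this equality at the unitary characters.
Every irreducible tempered representation of index $k$ is a summand of some $i_Q(\delta\chi)$ with $\chi$ unitary, so we obtain $z\eta=\iota\phi_k(h)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:key} {\normalfont(ii)}]
It remains to show that $\iota$ is surjective.
Let $\eta\in\cJ_k$, and take $h$ and $z$ as in Lemma \ref{Lem:rational}.
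By the regularity condition in Definition \ref{Def:J}, the family $\eta$ acts on each module $\Delta=\Delta(Q,\delta)$ appearing in (\ref{eq:add}).
Hence $h\Delta=z\eta\Delta\subseteq z\Delta$.
This inclusion passes to direct sums and summands, so (\ref{eq:add}) gives $h\,\wh\bE_k\subseteq z\,\wh\bE_k$ for every $\fm$.
Applying it to the unit element, we see that the class of $\phi_k(h)$ in $\bE_k/z\bE_k$ vanishes in every completion.
So $\phi_k(h)=z\epsilon$ for some $\epsilon\in\bE_k$, and $z(\eta-\iota(\epsilon))=0$.
Since $z$ is nonzero in $\cO_L$, the rational section attached to $\eta-\iota(\epsilon)$ on the family used in Lemma \ref{Lem:rational} is zero.
That family contains all irreducible tempered representations of index $k$ as summands of its unitary fibers.
Therefore $\eta=\iota(\epsilon)$.
\end{proof}

\begin{thebibliography}{BDD}

\bibitem[Ber1]{Ber} J.~Bernstein, \textit{Le ``centre'' de Bernstein} (r\'edig\'e par P.~Deligne), in: Repr\'esentations des groupes r\'eductifs sur un corps local, Hermann, Paris, 1984, 1--32.

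\bibitem[Ber2]{Ber2} J.~Bernstein, \textit{Representations of $p$-adic groups}, lecture notes by K.~Rumelhart, Harvard University, 1992.

\bibitem[BDK]{BDK} J.~Bernstein, P.~Deligne and D.~Kazhdan, \textit{Trace Paley--Wiener theorem for reductive $p$-adic groups}, J. Analyse Math. \textbf{47} (1986), 180--192.

\bibitem[BZ]{BZ} J.~Bernstein and A.~Zelevinsky, \textit{Induced representations of reductive $p$-adic groups I}, Ann. Sci. \'Ecole Norm. Sup. \textbf{10} (1977), 441--472.

\bibitem[BDD]{BDD} R.~Bezrukavnikov, S.~Dawydiak and G.~Dobrovolska, \textit{On the structure of the affine asymptotic Hecke algebras}, with an appendix by R.~Bezrukavnikov, A.~Braverman and D.~Kazhdan, Transform. Groups \textbf{28} (2023).

\bibitem[BW]{BW} A.~Borel and N.~Wallach, \textit{Continuous cohomology, discrete subgroups, and representations of reductive groups}, second edition, Amer. Math. Soc., 2000.

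\bibitem[BK]{BK} A.~Braverman and D.~Kazhdan, \textit{Remarks on the asymptotic Hecke algebra}, in: Lie groups, geometry, and representation theory, Progr. Math. \textbf{326}, Birkh\"auser, 2018, 91--108.

\bibitem[CPS]{CPS} E.~Cline, B.~Parshall and L.~Scott, \textit{Stratifying endomorphism algebras}, Mem. Amer. Math. Soc. \textbf{124} (1996), no.~591.

\bibitem[Da]{Da} J.-F.~Dat, \textit{On the $K_0$ of a $p$-adic group}, Invent. Math. \textbf{140} (2000), 171--226.

\bibitem[Fu]{Fu} R.~Fujita, \textit{Tilting modules of affine quasi-hereditary algebras}, Adv. Math. \textbf{324} (2018), 241--266.

\bibitem[GL]{GL} W.~Geigle and H.~Lenzing, \textit{Perpendicular categories with applications to representations and sheaves}, J. Algebra \textbf{144} (1991), 273--343.

\bibitem[GM]{GM} J.~Guilhot and V.~Miemietz, \textit{Affine cellularity of affine Hecke algebras of rank two}, Math. Z. \textbf{271} (2012), 373--397.

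\bibitem[Ka]{Ka} S.~Kato, \textit{An algebraic study of extension algebras}, Amer. J. Math. \textbf{139} (2017), 567--615.

\bibitem[Kl]{Kl} A.~Kleshchev, \textit{Affine highest weight categories and affine quasihereditary algebras}, Proc. Lond. Math. Soc. \textbf{110} (2015), 841--882.

\bibitem[KX]{KX} S.~Koenig and C.~Xi, \textit{Affine cellular algebras}, Adv. Math. \textbf{229} (2012), 139--182.

\bibitem[Lu]{Lu} G.~Lusztig, \textit{Cells in affine Weyl groups II}, J. Algebra \textbf{109} (1987), 536--548.

\bibitem[Me]{Me} R.~Meyer, \textit{Homological algebra for Schwartz algebras of reductive $p$-adic groups}, in: Noncommutative geometry and number theory, Aspects Math. \textbf{E37}, Vieweg, 2006, 263--300.

\bibitem[Na]{Na} K.~Naoi, \textit{Equivalence between module categories over quiver Hecke algebras and Hernandez--Leclerc's categories in general types}, Adv. Math. \textbf{389} (2021), 107916.

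\bibitem[OS]{OS} E.~Opdam and M.~Solleveld, \textit{Extensions of tempered representations}, Geom. Funct. Anal. \textbf{23} (2013), 664--714.

\bibitem[Re]{Re} D.~Renard, \textit{Repr\'esentations des groupes r\'eductifs $p$-adiques}, Cours Sp\'ecialis\'es \textbf{17}, Soc. Math. France, 2010.

\bibitem[SZ]{SZ} P.~Schneider and E.-W.~Zink, \textit{$K$-types for the tempered components of a $p$-adic general linear group}, J. Reine Angew. Math. \textbf{517} (1999), 161--208.

\bibitem[So]{So} M.~Solleveld, \textit{Periodic cyclic homology of reductive $p$-adic groups}, J. Noncommut. Geom. \textbf{3} (2009), 501--558.

\bibitem[Su]{Su} K.~Suzuki, \textit{Trace Paley--Wiener theorem for Braverman--Kazhdan's asymptotic Hecke algebra}, preprint, 2024.

\bibitem[Ta]{Ta} G.~Tabuada, \textit{Invariants additifs de dg-cat\'egories}, Int. Math. Res. Not. \textbf{2005}, no.~53, 3309--3339.

\bibitem[Wa]{Wa} J.-L.~Waldspurger, \textit{La formule de Plancherel pour les groupes $p$-adiques (d'apr\`es Harish-Chandra)}, J. Inst. Math. Jussieu \textbf{2} (2003), 235--333.

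\end{thebibliography}

\end{document}
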